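\documentclass[10pt,a4paper,twoside]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ol}{o}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\OF}{\mathcal{O}_F}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\vol}{{\rm vol}}

\newenvironment{pr}{\par\noindent{\it Proof:}\rm}{\hfill $\Box$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}

\begin{document}
\title[Residual length]{On the residual length of irreducible unitary
Banach space representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be odd and $F\neq\Q_p$ a finite extension of $\Q_p$. We construct
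absolutely irreducible admissible unitary Banach space representations of
$\GL_2(F)$ whose reduction has infinite length. Hence the residual finiteness
theorem of Colmez, Dospinescu and Pa\v{s}k\={u}nas holds only for $F=\Q_p$. The
examples occur in generic unitary deformations of a space of mod $p$
automorphic forms. As an application we obtain such representations for every
split connected reductive group over $F$ which is not a torus.
\end{abstract}

\section{Introduction}

Let $F$ and $K$ be finite extensions of $\Q_p$, and let $\ol$, $\varpi$ and $k$
be the integers, a uniformizer and the residue field of $K$. An admissible
unitary $K$-Banach space representation of a reductive group over $F$ is
{\it residually of finite length} if $\Theta/\varpi\Theta$ has finite length
for one, and then every, invariant open bounded lattice $\Theta$. For
$\GL_2(\Q_p)$ all topologically irreducible representations have this property.
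This was proved by V. Pa\v{s}k\={u}nas for $p\geq5$ (cf. \cite{Pas13}) and by
P. Colmez, G. Dospinescu and V. Pa\v{s}k\={u}nas in general (cf. \cite{CDP}).
It is the step that brings all irreducible representations within reach of the
$p$-adic local Langlands correspondence. To our knowledge the question has been
open for $\GL_2(F)$ whenever $F\neq\Q_p$.

We answer it negatively for all odd $p$ and all $F\neq\Q_p$. We construct an
absolutely irreducible admissible unitary representation of $\PGL_2(F)$ whose
reduction has infinite length (Cor. \ref{GL2}). The constituents of this
reduction are not exotic: up to twist, each of them occurs in a Hecke
eigenspace of mod $p$ automorphic forms. Parabolic induction then gives
counterexamples for all split connected reductive groups over $F$ other than
tori (Cor. \ref{split}). We have nothing to say about $p=2$, or about split
groups of higher rank over $\Q_p$.

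The method comes from work of T. Schmidt (cf. \cite{Schmidt}). There the
unitary lifts of a smooth representation are identified with the $\ol$-valued
deformations of its pseudocompact dual, and the tangent space, a group
${\rm Ext}^1$, is allowed to have infinite dimension. We apply this to a space
$\Omega$ of mod $p$ automorphic forms, which has infinite length. Its
deformations are unobstructed, but those of its subrepresentations are not. The
main result (Thm. \ref{main}) implies that any given nonzero finitely generated
subrepresentation is obstructed modulo $\varpi^2$ in almost every tangent
direction. There are only countably many such subrepresentations. So in almost
every lift of $\Omega$, all nonzero closed subrepresentations have a reduction
of infinite length.

The closest earlier results are the following. By work of R. Sorgdrager
\cite{Sor}, J. Zhao \cite{Zhao} and Dotto--Le--Le Hung--Morra \cite{DLLM}, an
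admissible unitary representation of $\GL_2(F)$, $p$ odd, with a central and an
infinitesimal character is residually of finite length (compare also
\cite{Ding}). Our examples show that irreducibility is no substitute for the
infinitesimal character, and we use \cite{Sor} and \cite{Zhao} to construct
them. For groups that are compact modulo the center, residual finiteness fails
as soon as the representation has infinite dimension; irreducible examples are
in \cite{Fu}. The gluing of injective representations along an Iwahori
subgroup, and its lift to characteristic zero, are taken from \cite{BP} and
\cite{Pas10}. Finally, B. Schraen \cite{Schraen} and Z. Wu \cite{Wu} proved
that supersingular representations are not finitely presented if $F\neq\Q_p$.
For the representations occurring in $\Omega$ we need, and prove, a stronger
statement: no open subgroup acts trivially on all the successive modules of
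relations.

\bigskip

The paper is arranged as follows. Section $2$ contains the commutative algebra,
and it is here that $[F:\Q_p]\geq2$ is essential. In section $3$ we construct
$\Omega$ and its deformations and state the main result, which is proved in
section $4$. Section $5$ draws the consequences for Banach space
representations.

\section{Modules over power series rings}\label{power}

Let $A=k[[x_1,...,x_d]]$ with maximal ideal $\m$, and put $x=x_1\cdots x_d$. If
$s$ is a power of $p$ we write $\m^{[s]}=(x_1^s,...,x_d^s)$. The submodule of
an $A$-module $Y$ killed by an ideal $I$ is denoted by $Y[I]$. All dimensions
are taken over $k$.

\begin{lem}\label{boxes}
Let $Y$ be of finite length and $s$ a power of $p$. Let $I\subseteq I'$ be
ideals of finite colength generated by monomials in $x_1^s,...,x_d^s$. Then
\[\dim Y[I]-\dim Y[I']\leq s^{-d}\dim(I'/I)\,\dim Y[\m^{[s]}].\]
\end{lem}
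\begin{pr}
Inserting intermediate ideals we may assume $I'=I+A\mu$ for a monomial
$\mu\notin I$ in the $x_l^s$ with $\m^{[s]}\mu\subseteq I$. Then
$\dim I'/I=s^d$, and $\mu$ maps $Y[I]/Y[I']$ injectively into $Y[\m^{[s]}]$.
\end{pr}

The next lemma is Macaulay's passage to initial terms.

\begin{lem}\label{macaulay}
Given $Y$ of finite length there is a finite family of monomial ideals
$I_\alpha$ such that, for all $j\geq1$ and all powers $s$ of $p$,
\[\dim Y[\m^j]=\sum_\alpha\dim A/(I_\alpha+\m^j),\qquad
\dim Y[\m^{[s]}]\leq\sum_\alpha\dim A/(I_\alpha+\m^{[s]}).\]
\end{lem}
\begin{pr}
Write the $k$-dual of $Y$ as $L/M$ with $L$ finite free, so that
$\dim Y[I]=\dim L/(M+IL)$. Choose a monomial order on $L$ that refines the
degree. Let ${\rm in}(M)$ be generated by the smallest monomials of the
elements of $M$. It is a direct sum of monomial ideals $I_\alpha$. A submodule
of finite colength and its initial module have the same colength. Now use
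${\rm in}(M+\m^jL)={\rm in}(M)+\m^jL$ and
${\rm in}(M+\m^{[s]}L)\supseteq{\rm in}(M)+\m^{[s]}L$.
\end{pr}

Let $\varphi$ be the $k$-linear endomorphism $x_l\mapsto x_l^p$ of $A$ and put
$\varphi^*Y=A\otimes_{\varphi,A}Y$. Since $\varphi$ is finite free of rank
$p^d$ we have $(\varphi^*Y)[\m^{[ps]}]=\varphi^*(Y[\m^{[s]}])$. A {\it
Frobenius system} is a sequence $(Y_n)_{n\geq0}$ of modules of finite length
with $\m Y_0=0$, together with surjections $\varphi^*Y_n\rightarrow Y_{n+1}$.
Then $\m^{[p^n]}Y_n=0$, and composition gives surjections
\[\theta_{m,n}:(\varphi^{n-m})^*Y_m\longrightarrow Y_n\qquad(m\leq n).\]
The numbers $p^{-nd}\dim Y_n$ decrease to a limit $\vol(Y)$. This is a
normalized length in the sense of G. Faltings (cf. \cite{Faltings}), whose
almost mathematics also suggested the last of the following conditions.

\begin{itemize}
\item[(F1)] There is a constant $C$ such that, for all $i\geq0$,
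\[\limsup_n\; p^{-(n-i)d}\dim Y_n[\m^{[p^{n-i}]}]\leq C.\]
\item[(F2)] There is an $i\geq0$ with $\m^{[p^{n-i}]}Y_n\neq0$ for all
$n\geq i$.
\item[(F3)] For all $m,a\geq0$ there is a $b\geq0$ such that
$x^{p^{a+b}-p^a}$ kills $\theta_{m,m+b}(1\otimes Y_m[\m^{[p^a]}])$.
\item[(F4)] For all $i\geq0$ there is an $m\geq i$ with
$\m^{[p^{n-i}]}\ker\theta_{m,n}=0$ for all $n\geq m$.
\end{itemize}

In the rest of this section we abbreviate $s_i=p^{n-i}$.

\begin{lem}\label{divisible}
Assume {\rm (F1)} and $\vol(Y)>0$. There are an infinite set $\cS$ of indices
$n$ and an integer $i_1\geq0$ such that, for each $i>i_1$,
\[x^{s_{i_1}-s_i}\,Y_n[\m^{[s_{i_1}]}]\neq0
\quad\text{for all but finitely many }n\in\cS.\]
\end{lem}
\begin{pr}
Let $I_{n,\alpha}$ be the ideals attached to $Y_n$ by Lem. \ref{macaulay}. Let
$\tau_n(i)$ be the number of $\alpha$ with $I_{n,\alpha}\subseteq\m^{s_i}$.
Then
\begin{equation}\label{lower}
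\tau_n(i)\,s_i^d/d!\leq\dim Y_n[\m^{s_i}]\leq\dim Y_n[\m^{[s_i]}].
\end{equation}
By (F1) and a diagonal argument there is an infinite set $\cS$ along which each
$\tau_n(i)$ is eventually constant, say equal to $\tau(i)\leq d!\,C$. The
integers $\tau(i)$ increase with $i$. So they have a constant value $\tau$ for
$i\geq i_0$. We first show that
\begin{equation}\label{upper}
\limsup_{n\in\cS}\;s_i^{-d}\dim Y_n[\m^{[s_i]}]\leq\tau
\qquad\text{for all }i\geq0.
\end{equation}
Let $i'\geq\max(i,i_0)$ and put $s=s_i$, $j=s_{i'}$. Suppose that a monomial
ideal $I$ contains a monomial of degree $<j$. If $b\in[0,s)^d$ is the exponent
of a monomial outside $I$, then $b_l<j$ for some $l$. Keep $b_l$ and replace
every other $b_\kappa$ by $\lfloor b_\kappa j/s\rfloor$. This gives a monomial
outside $I+\m^{dj}$, and for fixed $l$ the procedure is at most
$(s/j)^{d-1}$ to one. Hence
\[\dim A/(I+\m^{[s]})\leq d\,(s/j)^{d-1}\dim A/(I+\m^{dj}).\]
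For large $n\in\cS$ this applies to all but $\tau$ of the $I_{n,\alpha}$. By
Lem. \ref{macaulay} and Lem. \ref{boxes} we obtain
\begin{align*}
\dim Y_n[\m^{[s]}]&\leq\tau s^d+d\,(s/j)^{d-1}\dim Y_n[\m^{dj}]\\
&\leq\tau s^d+d^{d+1}(s/j)^{d-1}\dim Y_n[\m^{[j]}].
\end{align*}
So the left side of (\ref{upper}) is at most $\tau+d^{d+1}Cp^{i-i'}$. Letting
$i'\rightarrow\infty$ proves (\ref{upper}). The case $i=0$ gives
$\tau\geq\vol(Y)>0$.

Choose $i_1$ with $p^{i_1-i_0}\geq d$. Suppose that for some $i>i_1$ the
assertion fails for infinitely many $n\in\cS$. For these $n$ we have
$Y_n[\m^{[s_{i_1}]}]=Y_n[I']$, where
\[I'=\m^{[s_{i_1}]}+Ax^{s_{i_1}-s_i},\qquad\dim I'/\m^{[s_{i_1}]}=s_i^d.\]
For $i'\geq i$ let $I$ be generated by the monomials of degree $p^{i'-i_0}$ in
the elements $x_l^{s_{i'}}$. Then $I\subseteq\m^{s_{i_0}}\subseteq
\m^{[s_{i_1}]}$. We apply Lem. \ref{boxes} to $I\subseteq\m^{[s_{i_1}]}$ and to
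$I'\subseteq A$. Together with (\ref{lower}) this gives, for large $n$,
\[\tau\,\frac{s_{i_0}^d}{d!}\leq\dim Y_n[I]\leq
\Big(s_{i'}^d\binom{p^{i'-i_0}+d-1}{d}-s_i^d\Big)\,
s_{i'}^{-d}\dim Y_n[\m^{[s_{i'}]}].\]
Divide by $p^{nd}$, let $n\rightarrow\infty$ using (\ref{upper}), and then let
$i'\rightarrow\infty$. The result is
$\tau p^{-i_0d}/d!\leq\tau(p^{-i_0d}/d!-p^{-id})$, which is impossible.
\end{pr}

\begin{prop}\label{hartogs}
If $d\geq2$, no Frobenius system satisfies all of {\rm (F1)--(F4)}.
\end{prop}
\begin{pr}
Assume the contrary. Take $i$ as in (F2) and $m$ as in (F4) for this $i$. Then
$Y_n$ surjects onto the pullback under $\varphi^{n-m}$ of the nonzero module
$Y_m/Y_m[\m^{[p^{m-i}]}]$. Hence $\vol(Y)>0$, and Lem. \ref{divisible}
provides an integer $i_1$.

Now let $m$ be given by (F4) for the integer $i_1+1$. Put $a=m-i_1-1$ and take
$b$ as in (F3). Let $n\geq m+b$ and put $s=s_{i_1}$ and $s'=s/p=p^{a+n-m}$.
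Given $y\in Y_n[\m^{[s]}]$, choose a preimage
$\tilde y\in(\varphi^{n-m})^*Y_m$ and put $z=x^{s-s'}\tilde y$. For every $l$
the element $x_l^s\tilde y$ lies in $\ker\theta_{m,n}$. Since $d\geq2$ we have
$(x/x_l)^{s-s'}\in\m^{[s']}$, and therefore
\[x_l^{s'}z=(x/x_l)^{s-s'}x_l^s\tilde y=0.\]
Thus $z$ lies in $(\varphi^{n-m})^*(Y_m[\m^{[p^a]}])$. Pulling back (F3) under
$\varphi^{n-m-b}$ shows that $x^{s'-s'/p^b}$ kills
$\theta_{m,n}(z)=x^{s-s'}y$. So $x^{s_{i_1}-s_i}y=0$ for $i=i_1+1+b$. This
holds for all $n\geq m+b$ and all $y$, contradicting Lem. \ref{divisible}.
\end{pr}

We shall also use a standard eigenvalue argument.

\begin{lem}\label{order}
Let $M$ be a finitely generated module over a commutative noetherian
$\mathbb{F}_p$-algebra $B$. If $\gamma,\delta\in{\rm Aut}_B(M)$ satisfy
$\delta\gamma\delta^{-1}=\gamma^a$ with an integer $a>1$, then $\gamma$ has
finite order.
\end{lem}
\begin{pr}
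If $\mathfrak{p}$ is maximal among the associated primes of $M$, then
$M[\mathfrak{p}]$ is nonzero, torsion free over $B/\mathfrak{p}$, and stable
under all automorphisms. Hence $M$ has a finite invariant filtration whose
graded pieces are torsion free over domains. On each piece the finitely many
eigenvalues of $\gamma$ are permuted by $\lambda\mapsto\lambda^a$, so they are
roots of unity. Thus $\gamma^r-1$ is nilpotent for some $r\geq1$, and
$\gamma^{rp^j}=1$ for large $j$.
\end{pr}

\section{The deformation problem}

\subsection{Small representations}
From now on we {\bf assume} that $p$ is odd and that $d=[F:\Q_p]\geq2$. Let
$\OF$ be the integers of $F$, $\varpi_F$ a uniformizer and $e$ the ramification
index. Put $G=\PGL_2(F)$ and $G_0=\PGL_2(\OF)$. Let $H\subset G_0$ be the upper
Iwahori subgroup and $G_1$ its normalizer. Then $[G_1:H]=2$ and
\[G=G_0*_HG_1.\]
For $m\geq1$ let $U_m\subset G_0$ be the image of $1+p^mM_2(\OF)$. Let $N$ be
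the upper unipotent subgroup, and $N_m\subset N$, $m\in\Z$, the subgroup with
entries in $p^m\OF$. With $t={\rm diag}(p,1)$ we have $tN_mt^{-1}=N_{m+1}$. On
the $N_a$-fixed vectors of a smooth representation there is the Hecke operator
\[h_a(y)=\sum_{g\in N_a/N_{a+1}}gty.\]

Let $S\subset U_2$ be the image of
$\exp\big(p^2\OF\left(\begin{smallmatrix}0&1\\ \varpi_F&0\end{smallmatrix}
\right)\big)$. It is isomorphic to $\Z_p^d$. We call a smooth representation
$\pi$ over $k$ {\it small} if its dual $\pi^\vee$ is finitely generated over
$k[[S]]$. This passes to subquotients and finite direct sums. Since
$S^{p^m}\subset U_m$, a small $\pi$ admits a constant $C$ with
\begin{equation}\label{growth}
\dim\pi^{U_m}\leq Cp^{md}\qquad(m\geq1).
\end{equation}
We use the following theorem of Sorgdrager and Zhao (cf. \cite{Sor} and
\cite{Zhao}, Thm. 1.1 and the paragraph on Banach representations preceding
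it): {\it if the locally analytic vectors of an admissible unitary
representation of $\GL_2(F)$ have an infinitesimal character, then the
reduction of any invariant open bounded lattice is small.}

\subsection{Representations of automorphic type}
We say that an admissible smooth $G$-representation $\Omega$ over $k$ is {\it
of automorphic type} if it has the following properties.

\begin{itemize}
\item[(A1)] For $i=0,1$ the smooth $G_i$-representation $\Omega$ is injective
and contains every irreducible smooth $G_i$-representation.
\item[(A2)] Every finitely generated subrepresentation of $\Omega$ is small.
\item[(A3)] One has $\Omega^N=0$, and $h_0$ is locally nilpotent on
$\Omega^{N_0}$.
\end{itemize}

\begin{prop}\label{existence}
If $k$ is large enough there is a representation $\Omega$ of automorphic type.
It can be chosen so that each irreducible subquotient is an unramified twist of
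a subquotient of a Hecke eigenspace of mod $p$ automorphic forms on a definite
quaternion algebra.
\end{prop}
\begin{pr}
Fix an irreducible representation $\sigma$ of $G_0$, and let $q$ be the order
of the residue field of $F$. There is an irreducible two-dimensional mod $p$
representation $\bar\rho$ of ${\rm Gal}(\bar F/F)$ with a crystalline lift of
Hodge type $\sigma$ in the sense of \cite{GLS}. To see this, induce a
crystalline character $\chi$ of the unramified quadratic extension of $F$. For
each embedding of $F$ we may choose which of its two extensions carries the
larger Hodge--Tate weight. Changing this choice at one embedding, where the
weights differ by $\nu$, multiplies the quotient of $\bar\chi$ by its conjugate
by the $2\nu$-th power of an inertial character of order $q+1$. If $e\geq2$ we
can take $\nu=1$. If $e=1$ then $2\nu\leq2p<q+1$. In both cases one of the two
choices has irreducible reduction.

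By \cite{GK}, App. A, there are a totally real field $E$ and a modular
representation $\bar r$ of its Galois group satisfying the Taylor--Wiles
hypotheses, such that at every $w|p$ one has $E_w\cong F$ and $\bar r$ is an
unramified twist of $\bar\rho$. After a quadratic base change in which $p$
splits, $[E:\Q]$ is even. Let $D$ be the definite quaternion algebra over $E$
that is split at all finite places. By the weight part of Serre's conjecture
(cf. \cite{GLS}, \cite{GK}), $\bar r$ is modular for $D$ of weight $\sigma$ at
every $w|p$.

Fix $w|p$. Consider the $k$-valued automorphic forms on $D^\times$ of infinite
level at $w$, of a fixed sufficiently small level outside $w$, and with the
central character determined by $\bar r$. Let $\Omega_\sigma$ be their
localization at the maximal ideal of $\bar r$ in the Hecke algebra. It contains
$\sigma$. So its central character is unramified at $w$, and an unramified
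twist makes it a representation of $G$. As the level is small, it is a direct
summand of a finite sum of copies of $C^\infty(G_0,k)$, hence admissible and
injective for $G_0$. Each vector is killed by an ideal of finite colength in
the local Hecke algebra. So each irreducible subquotient is a subquotient of
the eigenspace of $\bar r$.

We check (A2) for $\Omega_\sigma$. Finitely many vectors lift to classical
forms of parallel weight two, with the Teichm\"uller central character. Over a
finite extension of $K$ these lifts lie in a finite direct sum $\Pi'$ of Hecke
eigenspaces of the Banach space of $p$-adic automorphic forms, each containing
a nonzero smooth vector. Since $\bar r$ is absolutely irreducible, each of
these eigenspaces has an infinitesimal character (cf. \cite{DPS}, Thm. 9.20 and
Rmk. 9.26; compare \cite{DLLM}, sect. 1). Because of the smooth vector it is
the trivial one. So the reduction of $\Pi'$ is small, and it contains the given
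vectors.

We check (A3). A smooth vector fixed by $N$ is fixed by ${\rm SL}_2(F)$. By
strong approximation such a form factors through the reduced norm, which is
excluded as $\bar r$ is irreducible. If $h_0$ were not locally nilpotent, it
would have a nonzero eigenvalue on the vectors fixed by the pro-$p$ Iwahori
subgroup (cf. \cite{Emerton}, sect. 3). This eigenvalue lifts to an eigenform
of weight two that is nearly ordinary at $w$. Then $\bar r$ would be reducible
at $w$ (cf. \cite{Wiles}, \cite{Hida}), a contradiction.

Finally let $\Omega'=\oplus_\sigma\Omega_\sigma$ and
$\Omega=\Omega'\oplus(\Omega'\otimes\eta)$, where $\eta$ is the unramified
quadratic character of $G$. Both $\Omega'$ and $\Omega$ satisfy (A1) for $G_0$.
Hence $\Omega'|_H$ is injective and contains all irreducible representations of
$H$. Since $\Omega|_{G_1}={\rm Ind}_H^{G_1}\Omega'$, (A1) also holds for $G_1$.
\end{pr}

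\subsection{Deformations}
Fix $\Omega$ of automorphic type and put $\cE={\rm End}_H(\Omega)$. This is a
profinite $k$-vector space. A basis of open subspaces is given by the
conditions $u(\Omega^{U_m})=0$.

For $u\in\cE$ let $\Omega_u$ be the module $\Omega\otimes_kk[\epsilon]$ over
the dual numbers, on which $G_0$ acts as before and $g\in G_1$ acts by
$(1+\epsilon u)g(1-\epsilon u)$. The two actions agree on $H$, so they define
an action $\cdot_u$ of $G$. By (A1) every element of the tangent space
${\rm Ext}^1_G(\Omega,\Omega)$ (cf. \cite{Schmidt}, sect. 3.4) arises in this
way. For $\xi\in k[G]$ and $v\in\Omega$ write
\[\xi\cdot_uv=\xi v+\epsilon D_u(\xi,v).\]
The element $D_u(\xi,v)$ is linear in $u$. It depends only on the values of $u$
on finitely many vectors.

All these deformations extend to $\ol$. Indeed, $\Omega^\vee$ is finitely
generated and projective over $k[[G_i]]$, so it lifts to a projective
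$\ol[[G_i]]$-module $P_i$. By projectivity over $\ol[[H]]$ the identity of
$\Omega^\vee$ lifts to an $H$-isomorphism $P_0\cong P_1$. This makes $P_0$ a
deformation of $\Omega^\vee$ to $\ol$. By duality (cf. \cite{ST} and
\cite{Schmidt}, sect. 6.1) it corresponds to an admissible unitary
representation $\Pi_0$ of $G$ whose unit ball $\Theta$ satisfies
$\Theta/\varpi\Theta=\Omega$. Again by projectivity, every $u\in\cE$ lifts to
an $H$-endomorphism $\tilde u$ of $\Theta$. We choose such a lift, with
$\tilde 0=0$. Let $\Pi_u$ be the Banach space $\Pi_0$ on which $G_0$ acts as
before and $g\in G_1$ acts by $(1+\varpi\tilde u)g(1+\varpi\tilde u)^{-1}$.
This is again an admissible unitary lift of $\Omega$ with unit ball $\Theta$.

Identify $\varpi\Theta/\varpi^2\Theta$ with $\Omega$. If $\xi\in\ol[G]$ and
$w\in\Theta/\varpi^2\Theta$ have reductions $\bar\xi$ and $v$, then
\begin{equation}\label{firstorder}
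\xi\cdot_uw=\xi\cdot_0w+\varpi D_u(\bar\xi,v).
\end{equation}
This is clear for elements of $G_0$ and $G_1$. It follows for all elements of
$G$ by induction on the length of a word.

Given $v\in\Omega$ and a subrepresentation $\pi'\subseteq\Omega$, put
\[\cE(v,\pi')=\{u\in\cE:\ D_u(\xi,v)\in\pi'\text{ for all }\xi\in k[G]
\text{ with }\xi v=0\}.\]
It is a closed subspace of $\cE$. It consists of those $u$ for which the
subrepresentation of $\Omega_u$ generated by $v$ meets $\epsilon\Omega$ inside
$\epsilon\pi'$. The following is our main result.

\begin{theo}\label{main}
Let $0\neq v\in\Omega^{N_0}$ and let $\pi'\subseteq\Omega$ be a small
subrepresentation. Then $\cE(v,\pi')$ is not open in $\cE$. In particular it is
nowhere dense and has Haar measure zero.
\end{theo}

\section{Proof of the main result}

Let $\pi=k[G]v$. It is small by (A2). Let $\mathcal{T}$ be the tree of the
amalgam $G_0*_HG_1$, that is, the barycentric subdivision of the Bruhat--Tits
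tree. Let $z_0,z_1$ be the adjacent vertices fixed by $G_0,G_1$. A vertex has
{\it type} $i$ if it lies in $Gz_i$. Types, and the indices of $G_n$ and $z_n$,
are read modulo $2$. Put
\[V_0=k[G_0]v,\qquad V_{n}=k[G_{n}]V_{n-1}\quad(n\geq1).\]
These finite dimensional spaces exhaust $\pi$.

The compact induction $\cF=k[G]\otimes_{k[G_0]}V_0$ is a direct sum of
subspaces $\cF_y$ indexed by the vertices $y$ of type $0$. Let
$\beta:\cF\rightarrow\pi$ be the natural surjection and $\cR$ its kernel. For a
vertex $z$ of type $n$ put
\[\cF(z,n)=\bigoplus_{\dist(y,z)\leq n}\cF_y,\qquad\cR(z,n)=\cR\cap\cF(z,n).\]
For $n\geq1$, $\cF(z,n)$ is the sum of the $\cF(z',n-1)$ over the neighbours
$z'$ of $z$. Hence $\beta\cF(z_n,n)=V_n$. The {\it relation modules} are
\[R(z,n)=\cR(z,n)\big/\sum_{z'}\cR(z',n-1),\qquad R_n=R(z_n,n)\qquad(n\geq1).\]
Each $R_n$ is a finite dimensional smooth representation of $G_n$.

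Let $\beta_u:\cF\rightarrow\Omega_u$ be the $G$-map extending the inclusion of
$V_0$. Then $u\in\cE(v,\pi')$ if and only if
$\beta_u(\cR)\subseteq\epsilon\pi'$.

\begin{lem}\label{prescribe}
Let $n\geq2$ and let $W\subseteq\Omega$ be an $H$-stable subspace with
$W\cap\pi\subseteq V_{n-2}$. For every $G_n$-map $f:R_n\rightarrow\Omega$ there
is a $u\in\cE$ with $u(W)=0$ and $\beta_u(r)=(-1)^n\epsilon f(r)$ for all
$r\in\cR(z_n,n)$.
\end{lem}
\begin{pr}
Write $r\in\cR(z_n,n)$ as $\sum_ggr_g$ with $r_g\in\cF(z_{n-1},n-1)$, where $g$
runs through representatives of $G_n/H$. The $r_g$ are unique modulo
$\cF(z_n,n-2)$. So $r\mapsto\sum_gg\otimes\beta(r_g)$ defines a $G_n$-map
\[R_n\longrightarrow k[G_n]\otimes_{k[H]}(V_{n-1}/V_{n-2}).\]
It is injective. Indeed, suppose $\beta(r_g)=\beta(r'_g)$ with
$r'_g\in\cF(z_n,n-2)$ for all $g$. Then $r$ is the sum of the elements
$g(r_g-r'_g)\in\cR(gz_{n-1},n-1)$ and of $\sum_ggr'_g\in\cR(z_{n-1},n-1)$.

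By (A1), $f$ extends to the induced representation. Thus
$f(r)=\sum_ggu(\beta(r_g))$ for an $H$-map $u:V_{n-1}\rightarrow\Omega$ that
vanishes on $V_{n-2}$. The hypothesis gives
$(W+V_{n-2})\cap V_{n-1}=V_{n-2}$. Since $\Omega$ is injective for $H$, we may
extend $u$ to an element of $\cE$ vanishing on $W$.

As $u(V_{n-2})=0$, induction on $j$ shows that $\beta_u=\beta$ on $\cF(z_j,j)$
for $j\leq n-2$. If $n$ is odd the same holds for $j=n-1$, and
\[\beta_u(r)=\sum_g(1+\epsilon u)g(1-\epsilon u)\beta(r_g)=-\epsilon f(r).\]
If $n$ is even, then $\beta_u=(1+\epsilon u)\beta$ on $\cF(z_{n-1},n-1)$, and
\[\beta_u(r)=\sum_gg(1+\epsilon u)\beta(r_g)=\epsilon f(r).\]
\end{pr}

\begin{lem}\label{level}
If $\cE(v,\pi')$ is open, there is a $c\geq1$ such that $U_c$ acts trivially on
all $R_n$.
\end{lem}
\begin{pr}
For some $m$, the space $\cE(v,\pi')$ contains all $u$ that vanish on
$W=\Omega^{U_m}$. Choose $n_1\geq2$ with $W\cap\pi\subseteq V_{n_1-2}$. By Lem.
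\ref{prescribe}, every $G_n$-map $R_n\rightarrow\Omega$ with $n\geq n_1$ has
its image in $\pi'$.

Fix $i\in\{0,1\}$ and let $G_i$ act on $C^\infty(G_i,k)$ by right translation.
Let $X\subseteq C^\infty(G_i,k)$ be the sum of the images of all $G_i$-maps
from the $R_n$ with $n\geq n_1$ and $n\equiv i$ mod $2$. It is the span of
their matrix coefficients. By (A1), $C^\infty(G_i,k)$ embeds in a finite power
of $\Omega$. Hence $X$ embeds in a finite power of $\pi'$, and $X^\vee$ is
finitely generated over $k[[S]]$.

The space $X$ is also stable under left translation, which commutes with $S$.
Let $\Gamma\subseteq G_i$ be the kernel of this left action. It is a closed
normal subgroup. We apply Lem. \ref{order} to $X^\vee$ and to the left
translations by
\[\gamma=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\delta=\begin{pmatrix}1+p&0\\0&1\end{pmatrix},\qquad
\delta\gamma\delta^{-1}=\gamma^{1+p}.\]
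It shows that $\Gamma$ contains a positive power of $\gamma$. So $\Gamma$ is
infinite, and it is open because $\mathfrak{sl}_2(F)$ is a simple Lie algebra
over $\Q_p$. The group $\Gamma$ acts trivially on the $R_n$ that define $X$.
Only finitely many other $R_n$ remain, and they are smooth and finite
dimensional.
\end{pr}

It remains to show that the conclusion of Lem. \ref{level} is false. A basis of
$N_0$ over $\Z_p$ identifies $k[[N_0]]$ with the ring $A$ of sect.
\ref{power}, the $1+x_l$ being the basis elements. Conjugation by $t$ induces
$\varphi$, and $Y[\m^{[p^a]}]=Y^{N_a}$. The modules
\[Y_n=At^nv\subseteq\pi\]
form a Frobenius system with $\theta_{m,n}(\xi\otimes y)=\xi t^{n-m}y$.

\begin{lem}\label{F123}
This system satisfies {\rm (F1), (F2)} and {\rm (F3)}.
\end{lem}
\begin{pr}
Let $m\geq i$ and $W=Y_m^{N_{m-i}}$, and choose $c$ such that $U_c$ fixes $W$.
For $n\geq m$ the space $t^{n-m}W$ is fixed by $N_{n-i}$ and by the lower
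triangular elements of $U_c$. For large $n$ it is therefore fixed by $U_{n-i}$,
a group normalized by $N_0$. So $\theta_{m,n}$ maps $(\varphi^{n-m})^*W$ into
$\pi^{U_{n-i}}$, and (\ref{growth}) gives
\[p^{(n-m)d}\dim W\leq Cp^{(n-i)d}+p^{(n-m)d}\dim Y_m-\dim Y_n.\]
Dividing by $p^{nd}$ and letting $n\rightarrow\infty$ we find
\[p^{-md}\dim Y_m^{N_{m-i}}\leq Cp^{-id}+\big(p^{-md}\dim Y_m-\vol(Y)\big).\]
The last term tends to zero as $m\rightarrow\infty$, whence (F1).

By (A3) there is an $i\geq0$ such that $N_{-i}$ does not fix $v$. Then
$N_{n-i}$ does not fix $t^nv$, which is (F2). Finally $h_a=t^ah_0t^{-a}$ is
locally nilpotent on $\pi^{N_a}$, and
\[h_a^b(y)=\sum_{g\in N_a/N_{a+b}}gt^by=x^{p^{a+b}-p^a}t^by.\]
This gives (F3).
\end{pr}

Let $\cR_j$ be the sum of the $\cR(z,j)$ over all vertices $z$ of type $j$.
These are subrepresentations of $\cR$, increasing with $j$.

\begin{lem}\label{support}
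Let $m\geq j$ with $m$ even. Then $\cR_j\cap\cF(z_0,m)$ is the sum of the
$\cR(z,j)$ with $\dist(z,z_0)\leq m-j$.
\end{lem}
\begin{pr}
Let $r=\sum_zr_z$ be a finite sum with $r_z\in\cR(z,j)$, and suppose that
$r\in\cF(z_0,m)$. Among the vertices occurring choose $z$ at maximal distance
$\nu$ from $z_0$, and suppose $\nu>m-j$. By parity $\nu\geq2$. Let $z''$ be the
vertex at distance $2$ from $z$ on the path to $z_0$.

Consider a vertex $y$ with $\dist(y,z)=j$ and $\dist(y,z_0)=\nu+j$. It lies
outside the support of $r$. It also lies outside the support of every other
summand, since $z$ is the only vertex within distance $\nu$ of $z_0$ and $j$ of
$y$. So $r_z$ has no component at $y$. All remaining vertices of type $0$
within distance $j$ of $z$ are within distance $j$ of $z''$. Hence
$r_z\in\cR(z'',j)$, and we may replace $z$ by $z''$. After finitely many such
steps $\nu\leq m-j$.
\end{pr}

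\begin{lem}\label{F4}
If some $U_c$ acts trivially on all $R_n$, then {\rm (F4)} holds.
\end{lem}
\begin{pr}
Put $\ell=2e=\dist(z_0,tz_0)$. We begin with two observations.

First, let $z$ be of type $j\geq1$ with $\dist(z,z_0)\leq\ell\nu$ for an
integer $\nu\geq0$. Write $z=gz_j$ with $\dist(gz_0,z_0)\leq\ell\nu$. The
Cartan decomposition gives $g^{-1}U_{c+\nu}g\subseteq U_c$. So $N_{c+\nu}$
fixes $z$ and acts trivially on $R(z,j)$. By Lem. \ref{support} it follows that
for $1\leq j\leq\ell n$ and all $l$
\begin{equation}\label{peel}
x_l^{p^{c+n-\lfloor j/\ell\rfloor}}\big(\cR_j\cap\cF(z_0,\ell n)\big)
\subseteq\cR_{j-1}\cap\cF(z_0,\ell n).
\end{equation}

Secondly, remove from $\mathcal{T}$ an edge at a vertex $gz_0$, and let
$\mathcal{T}'$ be the component containing $gz_0$. For $r\in\cF$ let
$r|\mathcal{T}'$ be the sum of its components in $\mathcal{T}'$. Then
\begin{equation}\label{flux}
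\beta(r|\mathcal{T}')\in gV_{2j}\qquad\text{for all }r\in\cR_j.
\end{equation}
To check this we may take $r\in\cR(z,j)$. If the ball of radius $j$ about $z$
lies on one side of the edge, then $\beta(r|\mathcal{T}')=0$. Otherwise it
contains $gz_0$, and $r|\mathcal{T}'\in\cF(gz_0,2j)$.

Now fix $i\geq0$. Choose $j_0\geq0$ with
$\sum_{j>j_0}p^{c-\lfloor j/\ell\rfloor}\leq p^{-i-1}$, and $c'\geq0$ such that
$N_{c'}$ fixes $V_{2j_0}$. We claim that (F4) holds with $m=c'+i+1$.

Let $n\geq m$. An element of $\ker\theta_{m,n}$ has the form $\xi\otimes t^mv$
with $\xi\in A$ and $\xi t^nv=0$. Let $[v]\in\cF_{z_0}$ be the element
$1\otimes v$. Then $\xi t^n[v]$ lies in $\cR(z_0,\ell n)$. Fix $l$ and put
$\xi'=x_l^{p^{n-i-1}}\xi$. Repeated use of (\ref{peel}) shows that
\[r=\xi't^n[v]\in\cR_{j_0}.\]
Write $\xi'=\sum_gg\varphi^{n-m}(\xi_g)$, where $g$ runs through
representatives of $N_0/N_{n-m}$, and put $y_g=\xi_gt^mv$. Then
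\[\xi'\otimes t^mv=\sum_gg\otimes y_g,\qquad r=\sum_ggt^{n-m}\xi_gt^m[v].\]
Let $\mathcal{T}_g$ be the component containing $gt^{n-m}z_0$ after removing
the edge at this vertex that points towards $gt^{n-m-1}z_0$. The
$\mathcal{T}_g$ are pairwise disjoint, and the $g$-th summand of $r$ is
supported in $\mathcal{T}_g$. Hence $\beta(r|\mathcal{T}_g)=gt^{n-m}y_g$, and
(\ref{flux}) gives $y_g\in V_{2j_0}$. So each $y_g$ is fixed by $N_{c'}$.
Consequently $\xi'\otimes t^mv$ is killed by
$x_l^{p^{n-m+c'}}=x_l^{p^{n-i-1}}$. Thus $\xi\otimes t^mv$ is killed by
$x_l^{2p^{n-i-1}}$, and so by $x_l^{p^{n-i}}$.
\end{pr}

If $\cE(v,\pi')$ were open, then by Lem. \ref{level}, \ref{F123} and \ref{F4}
the system $(Y_n)$ would satisfy (F1)--(F4). Prop. \ref{hartogs} excludes this.
A closed subgroup of a profinite group which is not open is nowhere dense and
of measure zero, so Thm. \ref{main} follows.

\bigskip

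Remark: If $\pi$ were finitely presented, $R_n$ would vanish for large $n$. So
for the representations considered here, Prop. \ref{hartogs} and Lem.
\ref{F123} and \ref{F4} sharpen the theorem of Schraen and Wu.

\section{Applications to $p$-adic Banach space representations}

\subsection{Generic lifts}
The {\it reduction} of a closed subrepresentation $\Pi\subseteq\Pi_u$ is the
subrepresentation $(\Pi\cap\Theta)/\varpi(\Pi\cap\Theta)$ of $\Omega$.

\begin{theo}\label{generic}
There is a meagre subset $\mathcal{Z}\subset\cE$ of measure zero with the
following property. If $u\notin\mathcal{Z}$, then no nonzero closed
subrepresentation of $\Pi_u$ has a finitely generated reduction.
\end{theo}
\begin{pr}
Consider the pairs $(w,\pi')$, where $\pi'\subseteq\Omega$ is a finitely
generated subrepresentation and $w\in\Theta/\varpi^2\Theta$ reduces to a
nonzero vector $v\in\Omega^{N_0}$. Since $\Omega$ is a countable set, there are
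countably many such pairs. Put
\[\mathcal{Z}(w,\pi')=\{u\in\cE:\ \xi\cdot_uw\in\varpi\pi'\text{ for all }
\xi\in\ol[G]\text{ with }\bar\xi v=0\}.\]
By (\ref{firstorder}) this set is empty or a coset of $\cE(v,\pi')$. By (A2)
and Thm. \ref{main} the union $\mathcal{Z}$ of these sets is meagre and of
measure zero.

Suppose that $\Pi\subseteq\Pi_u$ is nonzero and closed, with finitely generated
reduction $\pi'$. As $N_0$ is a pro-$p$ group, $\pi'$ contains a nonzero
$N_0$-fixed vector $v$. Lift it to $\tilde w\in\Pi\cap\Theta$, and let $w$ be
the class of $\tilde w$ modulo $\varpi^2$. If $\bar\xi v=0$, then
$\xi\cdot_u\tilde w$ lies in $\Pi\cap\varpi\Theta=\varpi(\Pi\cap\Theta)$. Hence
$u\in\mathcal{Z}(w,\pi')$.
\end{pr}

We recall some general facts on admissible unitary representations. Their duals
are noetherian, so a nonzero one contains an irreducible closed
subrepresentation. Morphisms between them have closed image (cf. \cite{ST}).
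Being residually of finite length passes to subquotients and extensions, and it
is insensitive to finite extensions of $K$. Finally, an irreducible one has a
finite dimensional endomorphism algebra, and over a finite extension of $K$ it
becomes a finite direct sum of absolutely irreducible ones (cf. \cite{DS}).

\begin{cor}\label{GL2}
Let $p$ be odd and $F\neq\Q_p$. Over a sufficiently large $K$ there is an
absolutely irreducible admissible unitary representation of $\PGL_2(F)$, and
hence of $\GL_2(F)$, which is not residually of finite length. It can be chosen
so that all irreducible subquotients of its reduction are small and occur, up
to unramified twist, in Hecke eigenspaces of mod $p$ automorphic forms.
\end{cor}
\begin{pr}
Take $\Omega$ as in Prop. \ref{existence} and $u\notin\mathcal{Z}$. Let $\Pi$
be an irreducible closed subrepresentation of $\Pi_u$. By Thm. \ref{generic}
its reduction has infinite length. Over a finite extension of $K$, one of the
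absolutely irreducible summands of $\Pi$ has the same property. The irreducible
subquotients of its reduction are subquotients of a scalar extension of
$\Omega$.
\end{pr}

Together with \cite{CDP} this shows, for odd $p$, that the irreducible
admissible unitary representations of $\GL_2(F)$ are all residually of finite
length if and only if $F=\Q_p$.

\subsection{Split reductive groups}
Let $\mathbb{G}$ be a split connected reductive group over $F$, and let $P=MQ$
be a parabolic subgroup of $\mathbb{G}(F)$ with unipotent radical $Q$. We use
that the functor of $Q$-coinvariants sends an irreducible admissible
representation over $k$ to zero or to an irreducible admissible representation
of $M$ (cf. \cite{AHV}, \cite{HV}). Being right exact, it preserves admissible
representations of finite length.

\begin{cor}\label{split}
Let $p$ be odd and $F\neq\Q_p$, and assume that $\mathbb{G}$ is not a torus.
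Over a sufficiently large $K$ there is an absolutely irreducible admissible
unitary representation of $\mathbb{G}(F)$ which is not residually of finite
length.
\end{cor}
\begin{pr}
Choose $P$ such that $M$ has semisimple rank one. The adjoint map
$M\rightarrow\PGL_2(F)$ is open, and its image is normal of finite index. The
representation of Cor. \ref{GL2} has finite length when restricted to this
image. So one of its constituents gives an irreducible admissible unitary
representation $\Pi_M$ of $M$ which is not residually of finite length.

The continuous parabolic induction of $\Pi_M$ is admissible and unitary. Let
$\Pi$ be an irreducible closed subrepresentation of it, with unit ball
$\Theta'$. Suppose that $\Theta'/\varpi\Theta'$ has finite length. Evaluation
at the identity maps $\Theta'$ onto a nonzero bounded $M$-stable submodule
$L\subset\Pi_M$. The representation $L/\varpi L$ is a quotient of
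$(\Theta'/\varpi\Theta')_Q$, so it is admissible of finite length. The
$\varpi$-adic completion of $L$ is therefore the unit ball of an admissible
unitary representation of $M$ which is residually of finite length. This
representation maps nontrivially to $\Pi_M$, hence onto it. That contradicts
the choice of $\Pi_M$. So $\Pi$ is not residually of finite length, and we pass
to an absolutely irreducible summand as before.
\end{pr}

\end{document}
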